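# A Constant-Factor Approximation to Multidimensional Procurement Cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a buyer who must obtain $m$ items from $n$ sellers and wants to minimize her expected payment. Sellers have additive private costs, drawn independently from known distributions. Prior algorithms take time polynomial in the number of seller types, which is exponential in $m$, and approximations to optimal revenue do not carry over. We give a polynomial-time mechanism whose expected payment is within an absolute constant of the optimum, for any number of sellers and items and without regularity assumptions. It is exactly Bayesian incentive compatible, ex-post individually rational, and always obtains every item. Bayesian incentives are necessary: the worst-case loss from dominant strategies is a factor $\Theta(m)$, already for two identical sellers. The main ingredient is a convex lower bound on a seller's expected payment, with one part that prices reliable supply and one that prices occasional supply.

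## 1 Introduction

In this paper, we study how cheaply a buyer can procure a list of items from competing sellers. A city must assign all of its bus routes, and a manufacturer must source every component of a product. Each supplier can handle many items and privately knows what each one costs. Our objective is the buyer's expected total payment, which is the production cost plus the sellers' information rents.

Minimizing payment requires a trade-off between recovering rents and guaranteeing supply. Suppose there are two sellers, and each cost is $1$ with probability $1/m$ and $0$ otherwise. Efficient production costs $1/m$ in expectation, but separate second-price auctions pay about $2$. An entry fee could recover most of this rent. However, a seller may decline the fee, and someone must then be paid to supply in her place.

The single-item problem is solved by Myerson [16]. Minooei and Swamy [15] initiate the algorithmic study of Bayesian payment minimization for covering problems, including multi-item procurement. Their algorithms, and those based on reduced forms [1, 6], require an explicit list of types. With independent item costs, that list has exponential length. To our knowledge, the best guarantee available in time polynomial in the item distributions is the factor $m$ from separate optimal auctions. Can a polynomial-time mechanism achieve a constant factor?

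For revenue from additive buyers, the corresponding question has a positive answer [3, 19, 7]. Subtracting costs from a large constant turns procurement into a sale, but this does not preserve approximation ratios. A constant fraction of the optimal savings can still leave a bill far above the optimal one.

**Our Results.** We work in the covering model of [15], where every item must be supplied by at least one seller. Our contributions are:

- *A payment benchmark.* Every mechanism can be summarized, seller by seller, by a polynomial-size *plan*. The plan promises as much supply as the mechanism, and its convex *budget* is at most a constant times the seller's expected payment (Theorem 1).
- *A constant-factor approximation.* We give a Bayesian incentive compatible, ex-post individually rational mechanism with expected payment $O(\mathrm{OPT})$. It is constructed in polynomial time and runs in expected polynomial time (Theorem 2).
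- *A tight gap for dominant strategies.* The best dominant-strategy mechanism pays at most $m\cdot\mathrm{OPT}$, and sometimes at least $(m/64)\cdot\mathrm{OPT}$ (Theorem 3). For revenue, this gap is constant [19].

Our constant is very large, and we do not optimize it. Our mechanism sometimes buys an item from more than one seller, as the covering model permits, and it pays for every copy.

**Our Approach: A Single-Seller Lower Bound.** Fix a seller's cost for one item. Her probability of supplying that item still varies with her other costs, and we treat the two tails of this variation separately.

The lower tail measures how reliably she supplies. We reproduce it with a *ladder*: she picks a tier, pays its fee, and then faces separate item prices. To bound the rent this leaves, we shift her cost distribution upward in stages. Each shift lowers her utility in the optimal mechanism, and that utility cannot fall below zero.

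The upper tail consists of rare events in which she supplies more than usual. We cannot discard it, because with many sellers these events can account for most of the supply. We reproduce it with optional *raises* of the prices, and bound their cost by the entropy of the layers of her utility function.

**Combining Sellers Using Single-Item Rules.** A plan describes a seller's supply of each item through her cost for that item and a state with a fixed distribution. Coverage then becomes one single-item feasibility constraint per item, and a convex program chooses all plans. The actual states are more favorable than the fixed distribution. We degrade them until they match it exactly, and compensate with additional purchases so that incentives are unchanged.

**Related Work.** Entry fees that exploit the concentration of total surplus appear in [2, 3, 19]. Cai, Oikonomou, and Zhao [8] compute approximately revenue-optimal mechanisms from item marginals under packing constraints. Bhawalkar et al. [4] study multidimensional procurement in which the buyer maximizes value under a budget. In these problems a mechanism may discard a constant fraction of the allocation, which covering does not allow.

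Goldner, Lundy, and Tsilivis [11] bound expected utility from above by replacing coordinates one at a time and by averaging a multi-item mechanism into single-item ones. We use both devices in Lemma 2 to bound it from below. Our doubly exponential scales are those of chaining [18]. Replacing reports by surrogates with a prescribed distribution follows [13], and Bernoulli factories are used for exact incentive compatibility in [9, 4].

## 2 Preliminaries

### 2.1 The covering environment

Seller $i$ can supply one copy of item $j$ at cost $C_{ij}\ge0$, and costs add across items. The $C_{ij}$ are independent, with explicitly given finite supports and rational data. A mechanism receives reports from these supports, chooses a nonempty set of suppliers for each item, and makes payments.

Let $x_i(c)$ be seller $i$'s vector of supply probabilities when she reports $c$, and let $P_i(c)$ be her expected payment. Both average over the other sellers and the mechanism's coins. The mechanism is Bayesian incentive compatible (BIC) and interim individually rational (IR) if, for all $c,c'$,
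$$u_i(c):=P_i(c)-c\cdot x_i(c)\ \ge\ \max\{0,\ P_i(c')-c\cdot x_i(c')\}.$$
Let $\mathrm{OPT}$ be the minimum expected total payment of such a mechanism. Requiring exactly one supplier per item can only increase this minimum. Ex-post IR means that truthful utility is nonnegative in every outcome.

When discussing one seller, we drop $i$. Her costs have distribution $\mu$, and item $j$ has support $T_j$ and distribution function $F_j$. For consecutive points $t<t'$ of $T_j$ and any costs $y$ of the other items, BIC gives
$$x_j(t',y)\ \le\ \frac{u(t,y)-u(t',y)}{t'-t}\ \le\ x_j(t,y).\tag{1}$$
Thus $u(\cdot,y)$, interpolated linearly, is convex and nonincreasing.

Throughout, $O(\cdot)$ hides absolute constants. Running times count real arithmetic operations, including $\exp$ and $\log$, and draws of uniform random numbers. Let $L\ge2$ be the least integer such that every cost vector of every seller has probability at least $2^{-2^L}$. Then $2^L$ is polynomial in the input size. Set
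$$p_k=2^k,\qquad \lambda_k=2^{-\Lambda p_k},\qquad \eta=\lambda_1^2,\qquad \delta_1=1-\eta,\qquad \delta_k=2^{-p_k}\ \ (k\ge2).$$
The absolute integer constant $\Lambda\ge6$ is fixed after Lemma 5, which does not depend on it.

### 2.2 Ladders, raises, and plans

A *price* for item $j$ is an element of $T_j\cup\{\bot\}$. The symbol $\bot$ means no offer. It compares as smaller than every cost and counts as $0$ in arithmetic. A random price has *curve* $z(t)=\Pr[\text{price}\ge t]$, and every nonincreasing $z:T_j\to[0,1]$ arises in this way. A seller with cost $c$ supplies with probability $z(c)$ and earns $\int_c^\infty z$. Her expected earnings under a distribution function $G$ are $\int zG$.

A *ladder* consists of curves $z_{j1}\ge\dots\ge z_{jL}$ for each item. Put $z_{j,L+1}=0$ and
$$d_{jk}=z_{jk}-z_{j,k+1},\qquad \Delta_k(c)=\sum_j\int_{c_j}^\infty d_{jk}.$$
So $\Delta_k$ is the additional amount earned in tier $k$ relative to tier $k+1$.

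A family of *raises* specifies, for each item and prices $a<b$, a mass $\gamma_j(a,b)\ge0$ to be moved from price $a$ to price $b$. Its *extra supply*, *gain*, and *full gain* are
$$e_j(c)=\sum_{a<c\le b}\gamma_j(a,b),\qquad A_j(c)=\sum_{a<b}\gamma_j(a,b)\big((b-c)^+-(a-c)^+\big),\qquad B_j(c)=\sum_{c\le a<b}\gamma_j(a,b)(b-a).$$
Let $\Gamma=\sum_j\sum_{a<b}\gamma_j(a,b)\,b\Pr[a<C_j\le b]$. Each $A_j$ is nonincreasing, and
$$B_j\le A_j,\qquad \sum_j\mathbb E[A_j-B_j]\le\Gamma,\qquad \sum_j\mathbb E[C_je_j(C_j)]\le\Gamma.\tag{2}$$

A *plan* is a ladder together with families of raises $\gamma^1,\dots,\gamma^L$, called *levels*, such that for every $j$ and $a$,
$$\sum_{\ell}\lambda_\ell^{-1}\sum_b\gamma^\ell_j(a,b)\ \le\ \Pr[\text{the tier-1 price of }j\text{ is }a].\tag{3}$$
A *state* $\sigma$ is either a tier $k$ or a boosted state $\ell^+$, for $1\le k,\ell\le L$. Boosted states have curves $z_{j\ell^+}=z_{j1}+e^\ell_j/\lambda_\ell$. The *nominal distribution* $\pi$ has $\pi_k=\delta_k/2$ for $k\ge2$ and $\pi_{\ell^+}=\lambda_\ell$, and puts the remaining mass on tier 1. The *nominal signal* for item $j$ is $(C_j,\sigma)$, with $\sigma\sim\pi$ independent of $C_j$.

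### 2.3 The budget of a plan

For a sum $\Delta$ of single-coordinate functions, define
$$\mathrm{Dev}_\beta(\Delta)=\max\{\mathbb E_\mu\Delta-\mathbb E_\nu\Delta:\ \nu\text{ a product distribution},\ \mathrm{KL}(\nu\|\mu)\le\beta\}.$$
For $s\ge1$,
$$\mathrm{Dev}_{s\beta}\le s\,\mathrm{Dev}_\beta,\qquad \Pr[\Delta<\mathbb E\Delta-\mathrm{Dev}_\beta(\Delta)]\le e^{-\beta}.\tag{4}$$
The first bound follows by mixing each marginal of $\nu$ with that of $\mu$. If the second failed, conditioning on the event would give divergence below $\beta$. Passing to the product of the marginals preserves the mean of $\Delta$ and does not increase the divergence, a contradiction.

For $h\ge0$, let $\psi(h)=\int_0^h\ln(1+s)\,ds$ and $\psi_p(h)=\int_0^h\min\{p,\ln(1+s)\}\,ds$. For a family $A=(A_j)$ of single-coordinate functions, define
$$\|A\|_p=\inf\Big\{V>0:\ \sum_j\mathbb E\,\psi_p\big(|A_j-\mathbb EA_j|/V\big)\le p\Big\}.$$
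This is a seminorm because $\psi_p$ is convex. It satisfies
$$\|A\|_p\le2\sum_j\mathbb E|A_j|,\qquad \|A\|_p\le\|A+A'\|_p\ \text{ if all }A_j,A'_j\text{ are nonincreasing}.\tag{5}$$
The first bound uses $\psi_p(h)\le ph$. For the second, center both functions and apply $\chi(A_j+A_j')\ge\chi(A_j)+\chi'(A_j)A_j'$ to $\chi(s)=\psi_p(|s|/V)$. The last term has nonnegative mean, since nonincreasing functions of one variable are positively correlated.

For a family of raises, let $V_p(\gamma)=\|A\|_p+\max_j\mathbb EA_j+\Gamma$. The *budget* of a plan is
$$\Phi=\sum_j\mathbb E[C_jz_{j1}(C_j)]+\sum_{k=1}^LD_k+\sum_{\ell=1}^LV_{p_\ell}(\gamma^\ell),\qquad D_k=\mathrm{Dev}_{4p_k}(\Delta_k)+\max_j\int d_{jk}F_j.$$
It is a convex function of the plan.

## 3 A single-seller lower bound on payments

In this section, we fix one seller in an arbitrary BIC, interim IR mechanism. Let $U>0$ be any upper bound on her expected payment $\mathbb E[u+C\cdot x]$. We construct a plan with budget $O(U)$ that promises as much supply as $x$.

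**Reliable supply:** Define the quantile curves
$$Q_{jk}(t)=\min\{w:\ \Pr[x_j(t,C_{-j})\le w]\ge\delta_k\}.$$
These form a ladder. However, a different item may drop sharply at each tier, making the maxima in $\sum_kD_k$ large. We therefore lower each curve only as far as a decrease in utility justifies. The next lemma performs one such step.

**Lemma 1.** *Let $z,s$ be nonnegative nonincreasing finite sequences, and let $w_i\ge0$ be weights whose zeros form a prefix. Suppose all prefix sums of $w(z-s)$ are at most $d\ge0$. Then there is a nonincreasing $z'$ with $\min\{z,s\}\le z'\le z$ such that all prefix sums of $w(z'-s)$ are nonpositive and $\sum_iw_i(z_i-z_i')\le d$.*

*Proof.* From left to right, take the largest $z_i'\le z_i$ that keeps the prefix sum nonpositive. Then $z_i'\ge\min\{z_i,s_i\}$. If $z_i'=z_i$, then $z'_{i+1}\le z_i'$. Otherwise, the prefix sum at $i$ is zero and $w_i,w_{i+1}>0$, so $z'_{i+1}\le s_{i+1}\le s_i\le z_i'$. The total removed equals the prefix sum of $w(z-s)$ at the last changed index, which is at most $d$. ∎

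**Lemma 2.** *There is a ladder with $z_{j1}=Q_{j1}$ and $z_{jk}\ge Q_{jk}$ for all $j,k$, such that $\sum_kD_k=O(U)$.*

*Proof.* Let $\epsilon=\eta^2/4$ and $K=2/\eta$. For product distributions $\nu^k$ with $\mathrm{KL}(\nu^k\|\mu)\le\epsilon p_k$, consider
$$\mathcal P(z,\nu)=\sum_k\Big(\mathbb E_\mu\Delta_k-\mathbb E_{\nu^k}\Delta_k+\max_j\int d_{jk}F_j\Big).$$
By (4), $\sum_kD_k\le(4/\epsilon)\max_\nu\mathcal P$. The function $\mathcal P$ is convex in $z$ and affine in the marginals of the $\nu^k$, and both range over compact convex sets. By the minimax theorem, it suffices to fix $\nu^1,\dots,\nu^L$ and find an admissible ladder with $\mathcal P\le4KU$.

First, we replace the $\nu^k$ by an increasing chain. For a distribution $\nu$ on $T_j$, let $r^\nu(t)=\Pr_\nu[C_j=t\mid C_j\le t]$, using $r^\mu(t)$ if the condition has probability zero. Then
$$F^\nu(t)=\prod_{t'>t}(1-r^\nu(t')),\qquad \mathrm{KL}(\nu\|\mu_j)=\sum_tF^\nu(t)\,\mathrm{kl}\big(r^\nu(t)\,\|\,r^\mu(t)\big),$$
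where $\mathrm{kl}$ is binary divergence. Define $\mu^k_j$ by the rates $\max\{r^\mu,r^{\nu^1},\dots,r^{\nu^k}\}$, and let $F^k_j$ be its distribution function. The product distributions $\mu=\mu^0,\mu^1,\dots,\mu^L$ have three properties:

- $F^k_j\le F_j^{\nu^{k'}}$ for all $k'\le k$.
- Hence, term by term, $\mathrm{KL}(\mu^k_j\|\mu_j)\le\sum_{k'\le k}\mathrm{KL}(\nu_j^{k'}\|\mu_j)$.
- $F^{k-1}_j-F^k_j$ equals $F_j^{k-1}$ times a nonnegative nonincreasing function.

Next, we move from $\mu^{k-1}$ to $\mu^k$ one coordinate at a time. Let $\rho_{jk}(t)=\mathbb E\,u(t,Y)$, where $Y$ follows $\mu^k$ on items before $j$ and $\mu^{k-1}$ on items after $j$. Put $s_{jk}=-\rho_{jk}'$ and $v_k=\mathbb E_{\mu^k}u$, with $\rho_{j,L+1}=0$ and $v_{L+1}=0$. Each $s_{jk}$ is nonincreasing, and telescoping gives
$$v_{k-1}-v_k=\sum_j\int s_{jk}\,(F^{k-1}_j-F^k_j).\tag{6}$$

The law of $Y$ has divergence at most $\epsilon(p_1+\dots+p_k)\le2\epsilon p_k$. For $k\ge2$, the event $x_j(t,\cdot)<Q_{jk}(t)$ has $\mu$-probability below $\delta_k$. Its probability under $Y$ is therefore at most $(2\epsilon p_k+\ln2)/\ln(1/\delta_k)\le1/2$. For $k=1$, Pinsker's inequality gives $\Pr[x_j(t,Y)\ge Q_{j1}(t)]\ge\eta-\sqrt\epsilon=\eta/2$. In both cases, (1) yields $Ks_{jk}\ge Q_{jk}$ between support points.

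We now construct the ladder inductively, maintaining for every $j$ and $b$ that
$$\int_0^bF_j^{k-1}z_{jk}\ \le\ K\int_0^bF_j^{k-1}s_{jk}.\tag{7}$$
This holds for $z_{j1}=Q_{j1}$. Suppose it holds for $k$, and let $C\sim\mu_j^{k-1}$ and $C'\sim\mu_j^k$. Since $F_j^k\le F_j^{k-1}$,
$$\begin{aligned}
\frac1K\int_0^bF_j^k(z_{jk}-Ks_{j,k+1})
&\le\int_0^bF^{k-1}_js_{jk}-\int_0^bF_j^ks_{j,k+1}\\
&=\mathbb E[\rho_{jk}(C)-\rho_{jk}(C\vee b)]-\mathbb E[\rho_{j,k+1}(C')-\rho_{j,k+1}(C'\vee b)]\\
&\le\mathbb E\rho_{jk}(C)-\mathbb E\rho_{j,k+1}(C')\\
&\le v_{k-1}-v_{k+1}.
\end{aligned}$$
The last two steps use that $u\ge0$ is nonincreasing and the chain is stochastically increasing.

For $k<L$, apply Lemma 1 to $z_{jk}$ and $Ks_{j,k+1}$. The weight of a support point is the integral of $F_j^k$ over the gap below it. The result $z_{j,k+1}$ satisfies (7) for $k+1$, is at least $\min\{z_{jk},Ks_{j,k+1}\}\ge Q_{j,k+1}$, and obeys
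$$\int d_{jk}F^k_j\le K(v_{k-1}-v_{k+1}).\tag{8}$$
For $k=L$, the preceding display gives (8) directly.

Finally, summation by parts, the third property of the chain together with (7), and then (6) give
$$\Sigma:=\sum_{k,j}\int d_{jk}(F_j-F^k_j)=\sum_{k,j}\int z_{jk}(F^{k-1}_j-F^k_j)\le K\sum_k(v_{k-1}-v_k)\le KU.$$
The differences of expectations in $\mathcal P$ sum to at most $\Sigma$. Writing $F_j=(F_j-F_j^k)+F_j^k$ and using (8), the maxima sum to at most $\Sigma+2KU$. Thus $\mathcal P\le4KU$. ∎

**Occasional supply:** The ladder omits the event that $x_j$ exceeds $Q_{j1}$. We restore it one probability height at a time. Fix an item $j$. For $h\in[0,1)$ and costs $y$ of the other items, let
$$a(h)=\max\{t\in T_j:Q_{j1}(t)>h\},\qquad b(h,y)=\max\{t\in T_j:x_j(t,y)>h\},$$
with $\max\varnothing=\bot$. The definition of $Q_{j1}$, applied at the first support point above $a(h)$, gives $\Pr_y[b(h,y)>a(h)]\le\eta$.

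The omitted event at height $h$ is $\mathcal X_h=\{a(h)<C_j\le b(h,C_{-j})\}$. If it has positive probability, let $\tau(h)\in T_j$ be a median of $C_j$ on this event. For each $(h,y)$ with $b(h,y)>a(h)$, create a raise
$$\text{from }a(h)\text{ to }\min\{b(h,y),\tau(h)\},\qquad\text{with mass }2\Pr[C_{-j}=y]\,dh.$$
Truncating at the median keeps $\Gamma$ small, and doubling the mass restores the supply.

**Lemma 3.** *These raises can be divided into levels so that the mass of level $\ell$ at every height is at most $2\lambda_\ell^2\,dh$, and $\sum_\ell V_{p_\ell}(\gamma^\ell)=O(U)$. In particular, (3) holds.*

*Proof.* By the choice of the median, the total $\Gamma$ is at most
$$\sum_j\int_0^12\tau(h)\Pr[\mathcal X_h]\,dh\le4\sum_j\int_0^1\mathbb E[C_j\mathbf 1_{\mathcal X_h}]\,dh\le4\,\mathbb E[C\cdot x]\le4U.$$

Set $H_1=0$ and $H_\ell=U/\lambda_\ell^3$ for $\ell\ge2$. The choice of $L$ ensures $u<H_{L+1}$. A raise with $a(h)\ne\bot$ has *rank* $\ell$ if $u(a(h),y)\in[H_\ell,H_{\ell+1})$. Call a raise *exceptional* if $a(h)=\bot$, or if it has rank $\ell\ge2$ and $\Pr[u(a(h),C_{-j})\ge H_\ell]>\lambda_\ell^2$. Call it *regular* otherwise. Exceptional raises go to level 1, and regular raises go to the level equal to their rank. The mass bound follows, using $\eta=\lambda_1^2$ for level 1. It implies (3) because $\sum_\ell2\lambda_\ell\le1$.

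To bound the budget, split $u$ into layers:
$$u_\ell=\min\{u,H_{\ell+1}\}-\min\{u,H_\ell\},\qquad R_{j\ell}(t)=\mathbb E[u_\ell\mid C_j=t],\qquad U_\ell=\mathbb Eu_\ell+2^{-\ell}U.$$
All three are zero for $\ell=0$ by convention, and $\sum_\ell U_\ell\le2U$. The density $(u_\ell+2^{-\ell}U)/U_\ell$ with respect to $\mu$ is at most $e^{O(p_\ell)}$, so its divergence is $O(p_\ell)$. Since $\mu$ is a product, the divergences of its marginals sum to no more than this. A density $1+g$ has divergence $\mathbb E[(1+g)\ln(1+g)-g]\ge\mathbb E\psi(|g|)$. Hence
$$\sum_j\mathbb E\,\psi\big(|R_{j\ell}-\mathbb ER_{j\ell}|/U_\ell\big)=O(p_\ell).\tag{9}$$
Convexity, together with $\psi(sh)\le s^2\psi(h)$ for $s\ge1$, now gives $\|R_{\cdot k}\|_{p_\ell}=O(2^{(k-\ell)/2}U_k)$ for $k\le\ell$.

*Norms of regular raises.* Let $A_{j\ell}$ be the gain from regular raises of rank $\ell$, and take consecutive support points $t<t'$. A raise contributes to $A_{j\ell}(t)-A_{j\ell}(t')$ only if $h<x_j(t',y)$ and $a(h)\le t$. The second condition implies $u(t,y)<H_{\ell+1}$. By (1),
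$$A_{j\ell}(t)-A_{j\ell}(t')\le2\,\mathbb E_y\big[(t'-t)x_j(t',y)\mathbf 1\{u(t,y)<H_{\ell+1}\}\big]\le2\sum_{k\le\ell}\big(R_{jk}(t)-R_{jk}(t')\big).$$
Thus (5) gives $\|A_{\cdot\ell}\|_{p_\ell}=O(\sum_{k\le\ell}2^{(k-\ell)/2}U_k)$. These bounds sum to $O(U)$.

*Means of regular raises.* Let $B_{j\ell}$ be the full gain from all raises of rank $\ell$. Fix $c$ and $y$, and let $a^*$ be the smallest $a(h)\ge c$ among these raises, if there is one. Their full gain at this $y$ is at most
$$2\int_0^1(b(h,y)-a^*)^+dh\ \le\ 2u(a^*,y)\ \le\ 2\big(u_\ell(c,y)+H_\ell\big).$$
The first inequality sums (1). Also $u(c,y)\ge H_\ell$, so $H_\ell\le2u_{\ell-1}(c,y)$. Therefore
$$B_{j\ell}\le4(R_{j\ell}+R_{j,\ell-1}).\tag{10}$$
With (2), this gives $\sum_\ell\max_j\mathbb EA_{j\ell}=O(U)$.

*Exceptional raises.* By (2) and (5), it suffices to bound their total expected full gain by $O(U)$. Raises from $\bot$ have no full gain. If cost $c$ has full gain from an exceptional raise of rank $\ell$, then $R_{j,\ell-1}(c)\ge\lambda_\ell^2H_\ell/2=U/(2\lambda_\ell)$. By (10), the total for rank $\ell$ is at most
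$$8\sum_{k\in\{\ell-1,\ell\}}\sum_j\mathbb E\big[R_{jk}\mathbf 1\{R_{jk}\ge U/(2\lambda_\ell)\}\big].$$
On the indicated event, $g=(R_{jk}-\mathbb ER_{jk})/U_k$ satisfies $g\ge R_{jk}/(2U_k)\ge1/(8\lambda_\ell)$. So $\psi(g)\ge g(\ln g-1)\ge p_\ell g$. By (9), the total is $O(U_{\ell-1}+U_\ell)$, and summing over $\ell$ finishes the proof. ∎

It remains to compare the supply of the plan with that of the mechanism.

**Lemma 4.** *Let $X=x_j(C)$, and let $Y=z_{j\sigma}(C_j)$ for a nominal signal. Then $\mathbb E\min\{Y,w\}\ge\mathbb E\min\{X,w\}$ for every $w$.*

*Proof.* For a tier $k$, put $\chi_h(t,k)=\mathbf 1\{z_{jk}(t)>h\}$. For a boosted state, put
$$\chi_h(t,\ell^+)=\chi_h(t,1)+\frac2{\lambda_\ell}\Pr_y\big[\text{raise }(h,y)\text{ has level }\ell,\text{ and }a(h)<t\le\min\{b(h,y),\tau(h)\}\big].$$
The second term is at most $2\lambda_\ell$ and vanishes when the first is $1$. Thus $\chi_h\in[0,1]$ and $\int_0^1\chi_h\,dh=Y$. It follows that $\min\{Y,w\}\ge\int_0^w\chi_h\,dh$ for $w\in[0,1]$, so it suffices to show $\mathbb E\chi_h\ge\Pr[X>h]$.

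Fix $t\le a(h)$. If some tier has $z_{jk}(t)\le h$, take the first such $k$, which is at least 2. Then $Q_{jk}(t)\le h$, and
$$\Pr[\chi_h=0\mid C_j=t]=\sum_{k'\ge k}\pi_{k'}\le\delta_k\le\Pr[X\le h\mid C_j=t].$$
If there is no such tier, then $\chi_h=1$. So costs at most $a(h)$ contribute at least $\Pr[X>h,\ C_j\le a(h)]$ to $\mathbb E\chi_h$. Costs above $a(h)$ contribute
$$2\Pr[\mathcal X_h,\ C_j\le\tau(h)]\ge\Pr[\mathcal X_h]=\Pr[X>h,\ C_j>a(h)].\qquad∎$$

Strassen's theorem [17] states that the inequalities in Lemma 4 imply a coupling with $\mathbb E[X\mid Y]\le Y$. Also, $Q_{j1}(t)\le\mathbb E[x_j(t,C_{-j})]/\eta$, so the first term of $\Phi$ is at most $U/\eta$. Together, the lemmas give our benchmark.

**Theorem 1** (Single-seller payment bound). *Suppose a seller in a BIC, interim IR mechanism has interim supply $x$ and expected payment at most $U>0$. There is a plan with $\Phi=O(U)$ such that, for each item $j$, the nominal signal can be coupled with a cost vector $C'\sim\mu$ so that*
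$$\mathbb E[x_j(C')\mid C_j,\sigma]\le z_{j\sigma}(C_j).$$

## 4 The single-seller mechanism

We now turn an arbitrary plan into a menu that costs $O(\Phi)$. We first sell the raises, and then attach them to the ladder.

### 4.1 Selling the raises

An *upgrade* multiplies the mass of each raise by a nonnegative number and charges a fee, which may be negative. Its *net gain* is the resulting gain minus the fee. Write $\tilde e_j$ for the extra supply under the upgrade that the seller chooses.

**Lemma 5.** *Let $p\ge2$ be an integer, let $\gamma$ be a family of raises, and let $V=V_p(\gamma)$. There is a random menu of upgrades, with multipliers at most $e^{O(p)}$, and a rule for choosing an optimal upgrade, such that:*

1. *The net gain is nonnegative and has expectation $O(V)$.*
2. *For all $j$ and $t$, and every decreasing event $\mathcal G$ in $C_{-j}$ of probability at least $3/4$,*
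$$\mathbb E[\tilde e_j\mathbf 1_{\mathcal G}\mid C_j=t]\ge2e_j(t),\qquad \mathbb E[\tilde e_j\mid C_j=t]=O(e_j(t)).$$

*The choice is computable in time polynomial in $p$ and the input size.*

The total expected gain $\sum_j\mathbb EA_j$ may be much larger than $V$, so we cannot simply give the raises away. Instead, we make the net gain behave like $V$ times a product of independent factors with mean one.

*Proof.* If $V=0$, give all raises for free with multiplier 3. Otherwise, it suffices to obtain a positive constant in place of $2$, since we can then scale all multipliers and fees.

We use the following observation twice. Let $0<W\le\overline W$ depend on $C_{-j}$ and the menu's coins, with $W$ nonincreasing in costs. Suppose $\mathbb EW=1$, $\mathbb E\overline W=O(1)$, and $\mathbb E[W\ln W]=O(p)$. Then, for some $\Theta=e^{O(p)}$,
$$\mathbb E\big[W\mathbf 1_{\mathcal G}\mathbf 1\{\overline W\le\Theta\}\big]\ge1/2.\tag{11}$$
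Indeed, Harris's correlation inequality gives $\mathbb E[W\mathbf 1_{\mathcal G}]\ge3/4$. Moreover, $\mathbb E[W\ln^+\overline W]\le\mathbb E[W\ln W]+1+\mathbb E[\overline W-W]=O(p)$. Markov's inequality under the density $W$ gives (11).

Arrange each item's raises along a line in decreasing order of $a$, giving a raise length $\gamma_j(a,b)(b-a)$. Raises may be split. A seller with cost $c$ has full gain from the initial segment of length $B_j(c)$. We use a separate menu for each of three parts of the line.

**The initial segment.** Let $A^0_j\in[0,4V]$ be the gain from positions $[0,4V]$. By (5), $\|A^0\|_p\le V$. Since $\psi_p(h)\ge h^2/10$ on $[0,4]$, we have $\sum_j\mathrm{Var}(A^0_j/V)\le10p$. Put
$$w_j=e^{A^0_j/V}/\mathbb Ee^{A^0_j/V}\in[e^{-4},e^4],\qquad W=\prod_jw_j,\qquad W_{-j}=W/w_j.$$
Offer any common multiplier $\theta\in[0,e^4\Theta]$ at fee $V\theta(\ln\theta-1+\sum_j\ln\mathbb Ee^{A^0_j/V})$. The net gain is $V\theta(1+\ln W-\ln\theta)$. It is maximized at $\theta=\min\{W,e^4\Theta\}$, where it lies in $[0,VW]$.

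We have $\theta\le e^4W_{-j}$ always, and $\theta\ge e^{-4}W_{-j}$ when $W_{-j}\le\Theta$. Also $\mathbb E[W_{-j}\ln W_{-j}]\le\sum_{j'}\mathrm{Var}(w_{j'})=O(p)$. Both claims for this part follow from (11), with $W_{-j}$ in both roles.

**The free raises.** For $g\ge2$, *band* $g$ consists of positions $[2^gV,2^{g+1}V]$. Let $M_g=2^gV\sum_j\Pr[B_j\ge2^gV]$. For $s\ge4$,
$$\sum_{g\ge2:\,2^g\le s}\min\{g,p\}2^g=O(\psi_p(s-1)).$$
Since $B_j\le A_j$, $\mathbb EA_j\le V$, and $\|A\|_p\le V$, it follows that
$$\sum_{g\ge2}\min\{g,p\}M_g=O(pV).\tag{12}$$

Cut each band $g\le p$ into $p$ consecutive *pieces* of equal length. Reorder each completely filled piece by increasing $b$, and cut it into $p$ *blocks* of length $\kappa_g=2^gV/p^2$. Give the following for free, with multiplier 1: all bands $g>p$, any incompletely filled piece, and the last block of every piece. Their expected full gain is at most $\sum_{g>p}M_g+\sum_{g\le p}2M_g/p=O(V)$. By (2), both claims hold for this part.

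**The remaining blocks.** For a remaining block, let $a^-$ be its smallest $a$ and $b^+$ its largest $b$. We claim that, summing over the remaining blocks of all items,
$$\sum\kappa_g\Pr[a^-<C_j\le b^+]\le\sum_{g\le p}M_g/p+\Gamma=O(V).\tag{13}$$
Let $\underline a$ and $\overline a$ be the extreme values of $a$ in the block's piece, and split the event at $\overline a$. The intervals $(\underline a,\overline a]$ of different pieces are disjoint, and $C_j\le\overline a$ implies $B_j\ge2^gV$. This accounts for $M_g/p$. Next, every raise in the following block has $a\le\overline a$ and $b\ge b^+$. So $\kappa_g\Pr[\overline a<C_j\le b^+]$ is at most that block's contribution to $\Gamma$. This proves (13).

Independently for each item, select at most one remaining block, choosing each block of band $g$ with probability $2^{-g}/p^2$. Let $g_j$ be its band, and let $r_j\in[0,1]$ be its gain divided by its length. Put $I_j=\mathbf 1\{C_j\le a^-\}$ and $\overline I_j=\mathbf 1\{C_j\le b^+\}$, so that $I_j\le r_j\le\overline I_j$. All of these are zero if no block is selected. Define
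$$Z_j=\mathbb E\,4^{g_jI_j},\qquad W=\prod_j\frac{4^{g_jI_j}}{Z_j},\qquad \overline W=\prod_j\frac{4^{g_j\overline I_j}}{Z_j},$$
where expectations include the selection. Then
$$1\le Z_j\le1+\sum_g2^g\Pr[B_j\ge2^gV]\le1+2\,\mathbb EB_j/V\le3.$$
By (12), $\mathbb E[W\ln W]\le\ln4\sum_{g\le p}gM_g/V=O(p)$. Since $4^g\cdot2^{-g}/p^2=\kappa_g/V$, (13) gives $\mathbb E\overline W=O(1)$. The same bounds hold for the products $W_{-j},\overline W_{-j}$ that omit item $j$, so (11) applies to them.

For a set $J$ of items, let $\varphi(J)=V\prod_{j\in J}4^{g_j}/\prod_jZ_j$. This function is increasing and supermodular. For every $\xi\in[0,4^p\Theta V]^m$, offer multiplier $\xi_j/\kappa_{g_j}$ on item $j$'s selected block, at fee $\max_J(\xi(J)-\varphi(J))$. Here $\xi(J)=\sum_{j\in J}\xi_j$. The net gain is
$$N(\xi)=\min_J\big(\varphi(J)-\xi(J)+\xi\cdot r\big).$$
Let $S=\{j:I_j=1\}$ and $\overline S=\{j:\overline I_j=1\}$. Then $0\le N(0)\le\max N\le\varphi(\overline S)=V\overline W$, which proves the first claim for this part.

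For the second claim, we select a convenient maximizer. Let $\xi_j^+=\varphi(\overline S)-\varphi(\overline S\setminus j)$ and $\xi_j^-=\varphi(S\cup j)-\varphi(S)$. Starting from any maximizer, none of the following steps decreases $N$.

1. Set $\xi_j=0$ outside $\overline S$, where $r_j=0$. The minimum may now be restricted to $J\subseteq\overline S$.
2. Lower each $\xi_j$ to at most $\xi_j^+$. While $\xi_j\ge\xi_j^+$, some minimizing set contains $j$, so $N$ has slope $r_j-1\le0$ in $\xi_j$.
3. If $\overline W\le4^p\Theta$, raise $\xi_j$ to $\xi^+_j$ on $S$, where $r_j=1$. The minimum may now be restricted to $J\supseteq S$. Then raise $\xi_j$ to at least $\xi_j^-$ on $\overline S\setminus S$. While $\xi_j\le\xi_j^-$, some minimizing set omits $j$, so the slope is $r_j\ge0$.

Consider a raise in a remaining block of band $g$, and a cost $t$ with $a<t\le b$. If its block is selected, then $j\in\overline S\setminus S$. Hence $\xi_j\le4^gV\overline W_{-j}$ always, and $\xi_j\ge(4^g-1)VW_{-j}/3$ when $\overline W_{-j}\le\Theta$. The selection probability divided by $\kappa_g$ is $1/(4^gV)$. The second claim now follows from (11) and $\mathbb E\overline W_{-j}=O(1)$.

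Finally, maximizing $N$ is a linear program. Its constraints can be separated by knapsack dynamic programming, because $\varphi(J)$ depends only on the integer $\sum_{j\in J}g_j\le mp$. ∎

We fix $\Lambda$ large enough that the multipliers for $p=p_\ell$ are at most $2^{-\ell}/\lambda_\ell$.

### 4.2 The menu of a plan

Given a plan, set $f_L=0$ and $f_k=f_{k+1}+\mathbb E\Delta_k-D_k$. The seller's menu is as follows:

1. She chooses a tier $k$ and pays $f_k$, breaking ties toward smaller $k$.
2. In tier 1, she also chooses one upgrade for each level, from the menus of Lemma 5. These menus are drawn in advance.
3. She faces the resulting random item prices, which are valid by (3).

Let $\hat u(c)$ and $\hat x(c)$ be her utility and supply under the optimal choice. Tier $L$ is free, so $\hat u\ge0$.

We also assign her a state $\sigma_j$ for each item. In tier $k\ge2$, the state is $k$. In tier 1, it is $\ell^+$ with probability $\lambda_\ell\tilde e^\ell_j/e_j^\ell(c_j)\le2^{-\ell}$, reading $0/0$ as $3$, and it is $1$ otherwise. Averaging over this last draw gives
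$$\mathbb E[z_{j\sigma_j}(c_j)]=\hat x_j(c).\tag{14}$$

**Lemma 6.** *The expected payment $\mathbb E[\hat u+C\cdot\hat x]$ is $O(\Phi)$. For all $j$ and $t$, the probabilities $q_\sigma=\Pr[\sigma_j=\sigma\mid C_j=t]$ satisfy*
$$q_k\le\pi_k/2\quad(k\ge2),\qquad 2\pi_{\ell^+}\le q_{\ell^+}\le O(\pi_{\ell^+}).$$

*Proof.* Her utility is at most $\Delta_L+\sum_{k<L}(\Delta_k-\mathbb E\Delta_k+D_k)^+$ plus the net gains from upgrades. We have $\mathbb E\Delta_L\le D_L$, because the point mass at the highest cost vector has divergence at most $p_L$ and earns zero. Integrating (4) gives
$$\mathbb E(\Delta_k-\mathbb E\Delta_k)^+=\mathbb E(\mathbb E\Delta_k-\Delta_k)^+\le2D_k.$$
So the ladder contributes at most $3\sum_kD_k$. By Lemma 5 and (2), the net gain and production cost of level $\ell$ are $O(V_{p_\ell}(\gamma^\ell))$. The remaining production cost is at most the first term of $\Phi$.

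Upgrades have nonnegative net gain, so choosing tier $k\ge2$ requires $\Delta_{k-1}<\mathbb E\Delta_{k-1}-D_{k-1}$. Given $C_j=t$, item $j$ falls short of its mean by at most $\int d_{j,k-1}F_j$. The other items must therefore fall short by more than $\mathrm{Dev}_{2p_k}(\Delta_{k-1})$. By (4), applied to those items, this has probability at most $e^{-2p_k}\le\delta_k^2\le\pi_k/2$.

Given $C_j=t$, the event $\mathcal G$ that $\Delta_k\ge\mathbb E\Delta_k-D_k$ for all $k<L$ is decreasing. It has probability at least $1-\sum_{k\ge2}\delta_k^2\ge3/4$, and it implies that she chooses tier 1. Lemma 5 now gives the bounds on $q_{\ell^+}$. ∎

## 5 A constant-factor approximation for many sellers

### 5.1 Choosing the plans

A *single-item rule* observes independent signals, one per seller, and selects one seller. Its *reduced form* lists each seller's selection probability given her signal. For explicitly given finite signal distributions, reduced forms constitute a polytope with a polynomial-time separation oracle. A rule inducing any given rational point of it can be computed in polynomial time [5, 6, 1]. These results also allow selecting nobody, which we exclude by requiring total selection probability 1.

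We choose a plan for every seller, and a reduced form $(\alpha_{ij})_i$ on nominal signals for every item $j$, to solve
$$\min\ \sum_i\Phi_i\qquad\text{subject to}\qquad \alpha_{ij}(t,\sigma)\le z_{ij\sigma}(t)\quad\text{for all }i,j,t,\sigma.\tag{15}$$

**Lemma 7.** *Program (15) has value $O(\mathrm{OPT})$.*

*Proof.* Apply Theorem 1 to each seller in an optimal mechanism. For item $j$, use the couplings to convert the nominal signals into independent cost vectors with the true distributions. Run the optimal mechanism on these vectors and select one of its suppliers of $j$. Given her signal $(t,\sigma)$, seller $i$ is selected with probability at most $z_{ij\sigma}(t)$. ∎

This is a convex program with polynomially many variables. Appendix B explains how to find a feasible point of value $O(\mathrm{OPT})$.

### 5.2 Covering every item without changing incentives

The single-item rules expect nominal signals. By Lemma 6, boosted states occur too often and tiers $k\ge2$ too rarely. Given $C_j=t$, we convert the state $\sigma$ into a surrogate $\sigma'$ in two steps.

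1. Keep a boosted state $\ell^+$ with probability $\pi_{\ell^+}/q_{\ell^+}$, and otherwise change it to $1$.
2. If the state is now $1$, redraw it from the tiers, with weight $\pi_1$ on tier 1 and weight $\pi_k-q_k$ on each tier $k\ge2$.

After the first step, state 1 has probability $\pi_1+\sum_{k\ge2}(\pi_k-q_k)$, which is the total weight in the second step. Thus $\sigma'\sim\pi$ for every $t$. Moreover, $z_{j\sigma'}(t)\le z_{j\sigma}(t)$ always. Appendix B performs both steps exactly without computing $q$.

The multi-seller mechanism is as follows:

1. Collect reports $c_i$. Independently for each seller, draw her menu, make her optimal choice, and generate her states and surrogates.
2. For each item $j$, run its single-item rule on the signals $(c_{ij},\sigma'_{ij})$ and buy from the selected seller.
3. Buy item $j$ from each unselected seller $i$ with probability $(z-\alpha)/(1-\alpha)$, where $z=z_{ij\sigma_{ij}}(c_{ij})$ and $\alpha=\alpha_{ij}(c_{ij},\sigma'_{ij})\le z$.
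4. Pay each seller her reported cost for the items she supplies, plus $\hat u_i(c_i)$.

**Theorem 2.** *For any number of sellers with independent additive costs, this mechanism always obtains every item, is BIC and ex-post IR, and has expected payment $O(\mathrm{OPT})$. It can be constructed in time polynomial in the description of the item distributions. It runs in polynomial time in expectation over the costs and its coins.*

*Proof.* Step 2 obtains every item, and step 4 gives a truthful seller utility $\hat u_i\ge0$ in every outcome.

Fix seller $i$, her menu, and her report $c'$, and suppose the others are truthful. For each item, their signals are independent and nominal. She is therefore selected with probability $\alpha$, and after step 3 she supplies with probability exactly $z$. By (14), her expected supply is $\hat x_i(c')$.

With true costs $c$, her expected utility is $\hat u_i(c')+(c'-c)\cdot\hat x_i(c')$. She could obtain this from the menu by imitating type $c'$, so it is at most $\hat u_i(c)$. This proves BIC.

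The expected payment is $\sum_i\mathbb E[\hat u_i+C_i\cdot\hat x_i]$, which is $O(\mathrm{OPT})$ by Lemmas 6 and 7. The running times follow from Lemma 5 and Appendix B. ∎

## Appendix A: Dominant strategies lose a linear factor

Here dominant-strategy truthfulness and individual rationality must hold at every cost profile, in expectation over the mechanism's coins.

**Theorem 3.** *Separate optimal auctions are dominant-strategy truthful and pay at most $m\cdot\mathrm{OPT}$. For every $m\ge2$, there is an instance with two sellers and i.i.d. costs in which every dominant-strategy, individually rational mechanism pays at least $(m/64)\cdot\mathrm{OPT}>0$.*

*Proof.* For the upper bound, fix item $j$ and run the optimal mechanism with all other costs resampled, buying only item $j$. Choose payments that give a seller with cost $t$ utility $\mathbb E\,u(t,C_{-j})$. By (1), this is a BIC, IR single-item mechanism, and it pays at most $\mathrm{OPT}$. The optimal single-item auction is dominant-strategy truthful and pays no more [16, 10]. Extra copies do not help in that problem, because virtual costs are nonnegative.

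For the lower bound, let each cost be $1$ with probability $1/m$ and $0$ otherwise. Let $\mathbf b_j$ be the $j$th unit vector. At profile $(\mathbf b_j,\mathbf b_j)$, the two sellers' probabilities of supplying $j$ sum to at least 1. A seller with zero costs can report $\mathbf b_j$, so
$$u_1(\mathbf 0,\mathbf b_j)+u_2(\mathbf b_j,\mathbf 0)\ge1.$$
Each of these two profiles has probability $\frac1m(1-\frac1m)^{2m-1}\ge\frac1{16m}$. Summing over $j$, the expected payment is at least $1/16$.

We now give a cheaper BIC mechanism. Each seller reports her set of expensive items and supplies all the others. An item that is expensive for both goes to the seller with the smaller set, or to both in a tie. A seller who reports $s$ expensive items supplies each of them with probability $q(s)=\Pr[1\in S',\ |S'|\ge s]$, where $S'$ is her rival's set. Pay her reported cost plus $u(s)=\sum_{r>s}q(r)$.

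If her true set has size $s$ and she reports a set of size $s'$, her utility is at most $u(s')+(s'-s)q(s')$. This is at most $u(s)$ because $q$ is nonincreasing, so the mechanism is BIC. Her expected payment is
$$u(s)+sq(s)\le u(0)=\mathbb E\big[|S'|\,\mathbf 1\{1\in S'\}\big]\le2/m.$$
Hence $\mathrm{OPT}\le4/m$. It is positive because the efficient production cost is $1/m$. ∎

## Appendix B: Implementation details

**Solving the program.** The feasible region of (15) is a bounded rational polytope with a polynomial-time separation oracle. The objective is convex and $2^{\mathrm{poly}}$-Lipschitz. It can be evaluated to any precision: $\mathrm{Dev}$ is a convex program over the marginals, and $\|\cdot\|_p$ is found by bisection. The ellipsoid method [12] therefore returns a rational feasible point with additive error $\varepsilon$, in time polynomial in the input size and $\log(1/\varepsilon)$.

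Take $\varepsilon=\sum_j\mathbb E\min_iC_{ij}\le\mathrm{OPT}$. If this is zero, every item has a seller whose cost is always zero, and the problem is trivial.

**Sampling the surrogates.** We can flip a coin of bias $q_\sigma$ by resampling the seller's other costs and her menu. We use Huber's Bernoulli factory [14]. Given $K>1$, $\varepsilon>0$, and a coin of unknown bias $q$ with $Kq\le1-\varepsilon$, it produces a coin of bias exactly $Kq$ with at most $9.5K/\varepsilon$ flips in expectation. Multiplication by $K\le1$ needs only one flip.

For the second surrogate step, draw a tier with probability proportional to $\pi$. If it is $k\ge2$, reject with probability $q_k/\pi_k\le1/2$ and repeat. This produces the required weights. In each round, the coin for tier $k$ is needed with probability $O(\pi_k)$ and uses $O(1/\pi_k)$ simulations. The expected total is $O(L)$.

For the first step, fix a constant $K_0$ with $q_{\ell^+}\le K_0\lambda_\ell/2$. The factory gives a coin of bias $q'=q_{\ell^+}/(K_0\lambda_\ell)\in[2/K_0,1/2]$ using $O(1/\lambda_\ell)$ simulations. A second application gives a coin of bias $(1-q')/(1-1/K_0)\le1-1/K_0$ at constant overhead.

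Draw an integer $s\ge0$ with probability $K_0^{-1}(1-1/K_0)^s$, and keep the boosted state if $s$ flips of the second coin all succeed. This happens with probability
$$\sum_{s\ge0}K_0^{-1}(1-q')^s=\frac1{K_0q'}=\frac{\pi_{\ell^+}}{q_{\ell^+}}.$$
Under the prior, this procedure is needed with probability $O(\lambda_\ell)$. So the first step also uses $O(L)$ simulations in expectation for each seller and item.
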